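\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{overcite}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\newtheorem*{theor}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{On the stability of positive entropy density in ground states of quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The entropy $S_N$ of $N$ consecutive spins is expected to be sublinear in the ground states of local Hamiltonians, unless the couplings are finely tuned. We prove that this expectation fails on an open set of translation-invariant nearest-neighbour interactions. We construct a chain which, after any sufficiently weak translation-invariant perturbation with exponential decay, has a unique translation-invariant ground state. Its entropy density $s>0$ does not depend on the perturbation, and it is an average of pure ground states with $S_N/N\to s$. Thus a volume law for entanglement and a violation of the third law of thermodynamics can be stable in one dimension, with no protecting symmetry. The proof combines a self-simulating Hamiltonian with a perturbation theory in which fault tolerance replaces the spectral gap.
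\end{abstract}

\section{INTRODUCTION}

The entropy $S_N$ of $N$ consecutive spins plays two roles. In a pure state it measures the entanglement between an interval and the rest of the chain. In a translation-invariant state its density $s=\lim S_N/N$ is the thermodynamic entropy.\cite{BR} The zero-entropy-density conjecture asserts that $s=0$ for pure translation-invariant states, and it was recently shown to be equivalent to half-chain Haag duality.\cite{LvL} The quasifree examples of Fannes, Haegeman, and Mosonyi\cite{FHM} and of Farkas and Zimbor\'as\cite{FZ} show that no stronger bound than sublinearity can hold. Ref.~\citeonline{FZ} ends by asking whether growth faster than logarithmic can be physically realized, in ground states of local interactions.

Specially designed Hamiltonians do give power-law and even linear growth.\cite{Irani,MS,ZAK,IL} Physical couplings, however, are never known exactly. One therefore wants to know whether such growth occurs on an \emph{open set} of interactions. To our knowledge, none of these models has been shown to withstand general perturbations.

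A closely related question is whether the third law of thermodynamics can fail robustly.\cite{AL} Residual entropy is common in models, but it is believed to disappear under perturbations. In classical chains it can persist within a symmetric class of couplings.\cite{WCS} Lavasani, Gullans, Albert, and Barkeshli asked whether it can survive all perturbations, and considered this unlikely for geometrically local systems.\cite{LGAB} Stable examples have since been found on expander graphs.\cite{YL,DKLOR} On Euclidean lattices, known degeneracy bounds exclude them for commuting codes and for homogeneous topological order.\cite{BPT,Haah} Stable gapless chains have been proposed in field theory,\cite{PMN} but these have vanishing entropy density.

In this paper we show that both questions have an affirmative answer on the chain $\Z$. We construct a nearest-neighbour interaction for which positive entropy density, and linear entanglement growth in pure ground states, survive every weak, translation-invariant, exponentially decaying perturbation. The entropy density can be made an arbitrarily large fraction of its maximal value. The dimension of the spins is finite but enormous. The pure ground states break translation symmetry, so our result concerns the physical question above and not the conjecture in its original form.

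The ground states lie in an infinite concatenation of quantum codes whose rates have a positive product, as in Ref.~\citeonline{YK}. The codes are enforced by Feynman--Kitaev clocks,\cite{KSV} and the clocks of each level are stored in the code of the level below. Such self-simulation is due to G\'acs.\cite{Gacs} We use the fixed-point method with growing blocks of Durand, Romashchenko, and Shen;\cite{DRS} a dissipative quantum version in two dimensions appears in Ref.~\citeonline{DST}. We also borrow cat-state measurements,\cite{Shor} round-robin gates,\cite{YTC} history states that hide their contents from local observables,\cite{GSY} and the idea of level reduction.\cite{AGP} The perturbation theory follows the iterative scheme of Bravyi, Hastings, and Michalakis,\cite{BHM,MZ} which requires a gap. We replace the gap by the property that many local operations are needed to create an excitation of low energy.

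In Sec.~II we construct the chain. In Sec.~III we study its zero-energy states. In Sec.~IV we state and prove the main theorem.

\section{A SELF-SIMULATING SPIN CHAIN}

We define a sequence of chains, indexed by a \emph{level} $k$. A site of level $k$ consists of $q_k$ qubits, and the quasilocal algebra is $\M_k$. Every bond carries the same 13 projections, called \emph{terms}. We write $H_I$ for the sum of the terms inside an interval $I$; the level will be clear from the context. A \emph{block} of $2^k$ consecutive sites will store one site of level $k+1$. The symbol $\Gamma_k$ stands for any number bounded by $\exp(Ck^C)$ with $C$ independent of $k$.

\subsection{Codes and gates}

Each site has $k^3$ \emph{control} qubits; its other qubits are the \emph{payload}. The $i$th payload qubits of the sites of a block form a \emph{column}. Label these sites by subsets $x\subset\{1,\dots,k\}$, and in a column put
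\[
X_A=\prod_{x\supset A}X_x,\qquad Z_B=\prod_{x\subset B}Z_x .
\]
These operators anticommute exactly when $A=B$. Take the $X_A$ with $|A|\le11$ and the $Z_B$ with $|B|\ge k-11$ as stabilizers. This gives a quantum Reed--Muller code\cite{Steane} with $\kappa_k=2^k-2\sum_{i\le11}\binom ki$ logical qubits $(X_A,Z_A)$, $11<|A|<k-11$. The supports of either family of stabilizers span the polynomials of degree at most 11 on $\mathbb F_2^k$, and such a polynomial can separate one point from eleven others. Hence:
\begin{itemize}
\item[(D)] A nontrivial product of at most 12 operators $X_x$ anticommutes with some $Z$-stabilizer, and likewise with $X$ and $Z$ exchanged.
\end{itemize}

Four columns are \emph{lanes}, with all qubits in the state $|0\rangle$. One is the \emph{ancilla}: its \emph{root} qubit is in $|+\rangle$ and its other qubits are in $|0\rangle$. All other columns are encoded. Of these, $2^{3k}$ are \emph{work columns}, with all logical qubits in $|0\rangle$. The logical qubits of the rest are the \emph{data qubits}, and they form a site of level $k+1$. This defines an isometry $E$ from that site into the payload of the block, and it prescribes
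\[
q_{k+1}=\kappa_k\,(q_k-k^3-2^{3k}-5).
\]
We start from $q_{k_1}=2^{5k_1}$ with $k_1$ large. By induction $2^{5k}\le q_k\le2^{k^2}$, and so
\begin{equation}\label{rate}
\prod_{k\ge k_1}\frac{q_{k+1}}{2^kq_k}>0 .
\end{equation}

For operators $\sigma_i\in\{X,Z\}$ on distinct qubits, define the gate
\[
\Lambda(\sigma_1,\dots,\sigma_r)=1-2\prod_i\frac{1-\sigma_i}2 .
\]
The NOT, CNOT and Toffoli gates are of this form. Let $\bar\sigma_i=\prod_{x\in S_i}\sigma_{i,x}$ be strings of $X$'s or of $Z$'s in distinct encoded columns, and let $Z_0$ act on a root. Since $(1-\bar\sigma_i)/2$ is the parity of $\sum_x(1-\sigma_{i,x})/2$,
\begin{equation}\label{robin}
\Lambda(Z_0,\bar\sigma_1,\dots,\bar\sigma_r)=\prod_{x_1\in S_1,\dots,x_r\in S_r}\Lambda(Z_0,\sigma_{1,x_1},\dots,\sigma_{r,x_r}).
\end{equation}

\subsection{Clocks}

The control qubits of a site hold a \emph{coordinate} in $\Z/2^k\Z$ and three \emph{tracks}, each with a left and a right integer \emph{counter}. Blocks begin at coordinate $0$. The string of counters on the first track of block $j$ is \emph{token} $j$. The second track of block $j$, followed by the third track of block $j+1$, is \emph{process} $j$. A bond is \emph{legal} if the contents of its two sites obey the following rules.
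\begin{enumerate}
\item The coordinate increases by one.
\item Adjacent counters of a token or process are equal, or else the left one is odd and the right one differs from it by one.
\item Token counters are $0$ or $1$. Process counters lie in $\{1,\dots,K\}$ in the left block and in $\{0,\dots,K\}$ in the right block, where $K$ is the length of the program below. The lowest value is called \emph{resting}. A nonresting counter also carries a \emph{mode}, real or dummy. Adjacent nonresting counters have the same mode.
\item The first counter of process $j$ in block $j+1$, unless resting, is real if and only if the last counter of token $j$ is $1$ and the first counter of token $j+1$ is $0$.
\end{enumerate}

By rule 2 a legal string changes its value at most once, at a \emph{wall}. The states of a process therefore form a path of \emph{times} $t=0,\dots,T$. At $t=0$ all counters rest and the wall is in the middle. The wall then sweeps alternately to the right and to the left, and the $r$th sweep raises the counters from $r-1$ to $r$. The states of a token form a path from $0\cdots0$ to $1\cdots1$.

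A legal configuration is given by the position of the blocks and by arbitrary, independent times for all tokens and processes. Process $j$ is real exactly when token $j$ is $1\cdots1$ and token $j+1$ is $0\cdots0$. Thus neighbouring processes are never both real. The same reasoning applies locally:
\begin{itemize}
\item[(X)] If all bonds meeting a block are legal, at most one process has real nonresting counters in that block.
\end{itemize}

A left (right) counter belongs to the bond on the left (right) of its site. A \emph{move} changes one counter by one, and keeps its mode if it is nonresting before and after. The bond of the counter must be legal before and after the move. A move does not change the legality of any bond. The moves on a bond fall into 12 classes, according to the counter and the parity of the lower value. In each class a control configuration takes part in at most one move.

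Each move $c\leftrightarrow c'$ has a \emph{label} $g$, acting on the payload of the two sites. It is the identity, a swap of two qubits, a gate $\Lambda$ with $r\le4$, or a \emph{guard} $(1+\sigma)/2$ on one qubit. The term of a class is the projection
\[
\sum_{c\leftrightarrow c'}\Big[\big(|c\rangle\langle c|+|c'\rangle\langle c'|\big)\otimes\big(1-\tfrac12g^2\big)-\tfrac12\big(|c\rangle\langle c'|+|c'\rangle\langle c|\big)\otimes g\Big].
\]
For a vector with control components $\psi_c$, a move contributes the energy
\begin{equation}\label{energy}
\begin{array}{ll}
\frac12\|\psi_{c'}-g\psi_c\|^2&\text{if $g$ is unitary},\\[2pt]
\frac12\|g(\psi_{c'}-\psi_c)\|^2+\|(1-g)\psi_c\|^2+\|(1-g)\psi_{c'}\|^2&\text{if $g$ is a guard}.
\end{array}
\end{equation}
The thirteenth term is the projection onto the illegal configurations of the bond.

\subsection{The program}

Only real processes have nontrivial labels, only from the third sweep on, and only on their own two blocks. A gate on at most four qubits is \emph{routed}. Each operand is swapped into its own lane and carried by swaps to a common site. The gate is applied there, and the swaps are undone. This takes a fixed number of sweeps.

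A \emph{test} of a circuit of logical gates has three parts.
\begin{enumerate}
\item Apply CNOTs from the root to all other ancilla qubits. Apply the circuit, with every gate controlled by the root and expanded by \eqref{robin}. Apply the CNOTs again.
\item Apply the guard $(1+X_0)/2$ on the root.
\item Undo part 1.
\end{enumerate}

Sweeps $3,\dots,5R+2$ consist of five identical \emph{rounds} of verification. A round has an even number $R\ge12$ of sweeps, the first and last without labels. It treats the two blocks separately and alike, and the label of a move acts only on the block containing its counter. It first guards the prescribed state of each lane and ancilla qubit. It then tests every stabilizer, and every logical $Z$ of the work columns. The test of such a string $Y$ applies the projection $(1+X_0Y)/2$. All these projections and guards commute, and their product is $EE^*$. Therefore:
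\begin{itemize}
\item[(V)] Any walk of the clock that crosses a round in either direction, without leaving it, applies $EE^*\otimes EE^*$.
\end{itemize}

In the remaining \emph{hot} sweeps, process $j$ tests a circuit for $1-2P$, for each of the 13 terms $P$ of level $k+1$ on the bond $(j,j+1)$. These circuits consist of gates $\Lambda$ with $r\le3$. Each gate involves at most one data qubit. Its other operands are work qubits, one per work column, and these are returned to $|0\rangle$ at the end. The operands of a gate thus lie in distinct columns, as \eqref{robin} requires.

Let $W_t$ be the product of the unitary labels up to time $t$, and put $E_t=W_t(E\otimes E)$. Between tests $W_t=1$. A guard $g$ at time $t$ satisfies
\begin{equation}\label{guard}
gE_t=E_t\ \text{ during verification},\qquad gE_t=E_t(1-P)\ \text{ in the test of }P .
\end{equation}

\subsection{Closing the recursion}

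The \emph{rule} of level $k$ takes as input $k$, the index of a term, and two control registers. For a class of moves it returns the label and the bitwise difference of $c$ and $c'$, both trivial if there is no move. For the thirteenth term it returns an illegality flag.

Suppose that a program $\pi$ of length at most $k$ computes the rule of level $k+1$ within $2^{k+1}$ steps of a fixed universal Turing machine. We obtain a circuit for $1-2P$ as follows.
\begin{enumerate}
\item Compute the tableau of the machine reversibly in $O(4^k)$ work qubits, copy its output, and uncompute the tableau.
\item Loop over the $O(q_{k+1}^4)$ possible labels and compare each with the output. On equality, apply the label if it is unitary, or copy $(1-\sigma)/2$ to the flag if it is a guard. Only the allowed gates are needed, since $\Lambda(\sigma,X)$ copies $(1-\sigma)/2$ into a work qubit.
\item Apply $Z$ to the flag. If the flag is $0$, add the difference to the control registers.
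\item Erase the flag and the output by repeating the guard part of step 2, and then step 1. This works because $c$ and $c'$ give the same output.
\end{enumerate}

The circuit is defined for every string $\pi$. Together with routing and verification it consists of a bounded number of nested loops, whose bodies we pad to equal lengths. Its length is $2^{O(k^2)}$, so the control data fit into $k^3$ qubits when $k_1$ is large. The label at a given time is found by arithmetic on that time, \emph{without running} $\pi$. We thus have an algorithm, polynomial in $k$, that computes the rule of level $k$ from the text $\pi$.

By Kleene's recursion theorem, used as in Ref.~\citeonline{DRS}, some program $\pi$ computes this rule for its own text. Its running time is polynomial in $k$. For all large $k$ it is therefore shorter than $k$ and halts within $2^k$ steps. We fix this program. For every sufficiently large $k_0$, each level $k\ge k_0$ then tests the terms of level $k+1$ as described.

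\section{RIGIDITY OF THE ZERO-ENERGY STATES}

\subsection{Passing from one level to the next}

Fix the position of the blocks, and regard block $j$ as a site of level $k+1$ together with auxiliary qubits. Choose a unitary $V_j$ on the block that takes $\psi\otimes|0\rangle$ to the state with correct coordinates, resting processes, a uniform superposition of token times, and payload $E\psi$.

Choose also a unitary $U_j$, controlled by tokens $j$ and $j+1$. If they are $1\cdots1$ and $0\cdots0$, it acts on process $j$ and the two payloads, and
\[
|\text{rest}\rangle\otimes\chi\ \longmapsto\ (T+1)^{-1/2}\sum_t|t,\text{real}\rangle\otimes W_t\chi .
\]
Otherwise it acts on the process alone and creates the uniform superposition in dummy mode. We make the same choices for all $j$.

The $U_j$ commute. Conjugation by $\prod U_j\prod V_j$ defines an isomorphism $\varphi$ from $\M_{k+1}$, tensored with the auxiliary qubits, onto $\M_k$. Both $\varphi$ and $\varphi^{-1}$ spread supports by at most one block. Let $z_j$ be the image of the projection onto $|0\rangle$ of the auxiliary qubits of block $j$. Define $\EE\colon\M_k\to\M_{k+1}$ by applying $\varphi^{-1}$ and taking the expectation in the auxiliary state $|0\rangle$. For local $a$,
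\begin{equation}\label{E}
\EE(a)=\frac1{\mathcal N}\sum_{c,c'}E_{c'}^*\,\langle c'|a|c\rangle\,E_c .
\end{equation}
Here $c,c'$ run over the $\mathcal N$ legal configurations of a long interval of blocks, with the two processes that leave the interval at rest. The isometry $E_c$ is the tensor product of the $E_t$ of the real processes and of copies of $E$ for the other blocks.

We shall use one more consequence of rule 2. Two legal strings of counters that differ only on six consecutive sites are joined by moves on these sites. Their modes can differ only before the third sweep. Hence:
\begin{itemize}
\item[(W)] The isometries of two legal configurations that agree outside six consecutive sites differ by a unitary on eight consecutive sites.
\end{itemize}

\begin{lem}\label{hide}
Let $O$ act on the payload of eight consecutive sites. During the test of a term $P$, the operator $E_t^*OE_t$ is a linear combination of $1$ and $P$. At all other times it is a scalar. Before the hot sweeps this holds for each of the two one-block factors of $E_t$.
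\end{lem}

\begin{proof}
Undo the routed gate in progress. This turns $O$ into an operator on the same sites, four operands, and the lanes. The lanes are then in a product state. We may therefore assume that $t$ lies between routed gates and that $O$ is a Pauli string with at most 12 factors in each column.

Before the controlled circuit, $E_t$ is a fixed ancilla vector tensored with the encoding. After it, $E_t$ is a sum of two such expressions with logical factors $1-P$ and $P$, where $P=0$ in verification. In both cases the claim follows from (D). During the controlled circuit,
\[
E_t=2^{-1/2}\big(|0\cdots0\rangle\otimes\hat EY_0+|1\cdots1\rangle\otimes D\hat EY_1\big).
\]
Here $\hat E$ encodes all logical qubits, $Y_0$ and $Y_1$ are isometries, and $D$ is a partial product of \eqref{robin} with the root set to $1$. The string $O$ cannot connect the two ancilla vectors. So it suffices to see that $\hat E^*D^*OD\hat E$ is a scalar for $O$ on the encoded columns.

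In each column that it touches, $D$ is diagonal in the $X$ basis or in the $Z$ basis. If $O$ is not diagonal in one of these bases, then by (D) it anticommutes with a stabilizer that commutes with $D$, and we get zero. Otherwise $O$ commutes with $D$, and (D) applies directly.
\end{proof}

\begin{lem}\label{local}
\textup{(a)} For a term $Q$ of level $k$, $\EE(Q)$ is a combination of terms of level $k+1$ with nonnegative coefficients of sum at most $1/2$.

\textup{(b)} For self-adjoint $a$ on six consecutive sites there is a number $\lambda$ such that $\pm(\EE(a)-\lambda)\le\Gamma_k\|a\|H_J$. Here $J$ consists of the blocks within distance two of the support of $a$.

\textup{(c)} Let $I$ be an interval of at least $20\cdot2^k$ sites. For each position $o\in\Z/2^k\Z$ of the blocks, let $J_o$ be the set of blocks inside $I$, without the three outermost on each side. Put $Z_o=\prod_{j\in J_o}z_j$. These projections are mutually orthogonal, and with $\Gamma_k$ independent of $I$,
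\[
1-\sum_oZ_o+\sum_oZ_o\,\varphi_o(H_{J_o})\le\Gamma_kH_I .
\]
\end{lem}

\begin{proof}
(a) By \eqref{energy} and \eqref{guard}, only the 13 hot guards contribute to \eqref{E}. Each contributes its term $P$ with weight at most $2/(T+1)$.

(b) For each $c$, at most $2^{6k^3}$ configurations $c'$ contribute to \eqref{E}. By (W) and Lemma~\ref{hide}, each summand $M$ lies in the algebra generated by at most two terms $P,P'$ on disjoint bonds. It therefore acts as a scalar $\lambda_M$ on the range of $(1-P)(1-P')$, and $\pm\mathrm{Re}(M-\lambda_M)\le2\|a\|(P+P')$. Summation gives the claim.

(c) Different $Z_o$ prescribe different coordinates at a common site, so they are orthogonal. We first prove a local estimate. Let $\psi$ be legal, with position $o$, on all bonds meeting blocks $j-1,\dots,j+2$, and let $\mathcal E$ be its energy on these bonds. We claim that for every term $P$ on $(j,j+1)$,
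\begin{equation}\label{loc}
\|(1-z_j)\psi\|^2+\|\varphi(P)\psi\|^2\le\Gamma_k\mathcal E .
\end{equation}

Fix all control variables except the times of tokens $j,j+1$ and of processes $j-1,j,j+1$. Write $\psi_c=W_c\chi_c$, where $W_c$ is the product of the $W_t$ of the real processes among these three. By \eqref{energy}, $\|\chi_c-\chi_{c'}\|^2\le2\mathcal E$ for each move of these processes, and for each token move made while they rest. These moves connect all of the at most $\Gamma_k$ values of $c$. So all $\chi_c$ lie within $(\Gamma_k\mathcal E)^{1/2}$ of one vector $\chi$.

Now take process $j$ real. By \eqref{energy}, $\chi$ satisfies each of its guards, conjugated by $W_t$, up to an error of the same form. The verification guards become commuting projections with product $EE^*\otimes EE^*$, so we may take $\chi$ in the range of this product. By \eqref{guard}, the hot guards then show that the logical $P$ is equally small on $\chi$. The vector with components $W_c\chi$ is fixed by $z_j$, and $\varphi(P)$ acts on it as $P$ acts on $\chi$. Summing over the fixed control variables gives \eqref{loc}.

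Coordinates and the legality of bonds commute with all terms. On any interval we can thus split a vector into $2^k$ legal parts and an illegal part, whose squared norm is at most its energy. Do this on $I$, and use $1-Z_o\le\sum_j(1-z_j)$ and \eqref{loc}. This bounds $1-\sum_oZ_o$ by $\Gamma_kH_I$. Doing it on four blocks bounds the projection $z_jz_{j+1}\varphi_o(P)$ by $\Gamma_k$ times the terms meeting these blocks. Summing over $P$, $j$ and $o$ completes the proof.
\end{proof}

A \emph{fault} is any operator on six consecutive sites. At each level, let $\B_n$ be the linear span of all products of at most $n$ faults and arbitrarily many terms, in any order. These spaces contain $1$, are invariant under translations and adjoints, and satisfy $\B_n\B_m\subset\B_{n+m}$.

\begin{lem}\label{reduce}
$\EE(\B_n)\subset\B_{\lfloor11n/12\rfloor}$.
\end{lem}

\begin{proof}
Insert a product with $n$ faults into \eqref{E}. Insert the control basis between its factors, and expand each fault into products of operators on separate blocks. We obtain a linear combination of \emph{histories}. Each step of a history is a fault, a move with its label, or the guard of an available move applied without moving. The isometry $E_c$ arises by running the processes from rest while skipping the hot guards. If we allow such skipping, we may assume that the history begins and ends with all processes at rest, and with the isometry $E$ on each block.

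A block is \emph{intact} if it has its original coordinates and all bonds meeting it are legal. Only faults can change this. A \emph{checkpoint} of a process is a moment at which it finishes crossing a round in real mode, provided that during the crossing its two blocks were intact and not hit by a fault. By (X) and (V), we may insert $EE^*$ on both blocks at such a moment. The beginning and the end of the history also count as checkpoints of every block.

The checkpoints cut the history of each block into \emph{segments}. A fault is \emph{near} block $j$ if it meets one of the blocks $j-2,\dots,j+2$. Consider a segment of block $j$ that contains at most one near fault. The block is intact at both ends of the segment, and hence throughout. There are two cases.

\emph{Case 1: all real counters in block $j$ stay below $5R$.} Then only verification labels act on the block, and none acts across its boundary. Each of them carries the one-block isometry of the current counters to that of the next ones. By (W) and Lemma~\ref{hide}, the segment contributes a scalar.

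\emph{Case 2: a real counter of a process $i\in\{j-1,j\}$ in block $j$ reaches $5R$.} We claim that all counters of process $i$ in block $j$ are real and at least $3$ throughout the segment, its ends included.

If not, choose one of them that the fault does not hit. It passes in real mode between the values $3$ and $5R-1$. Since $R\ge12$, it changes by at least $2R+4$ in a period without near faults. During this period the other block of process $i$ is intact. Indeed, the first illegal bond there would freeze a counter of process $i$ that is joined to ours by legal bonds, and rule 2 would keep ours within one of the frozen value. So process $i$ has a well-defined time and traverses $2R+2$ full sweeps of verification. This gives a checkpoint strictly inside the segment, a contradiction.

By the claim and (X), both ends of the segment are checkpoints of process $i$. Both of its blocks are therefore intact throughout, and no other process acts on them. The other block thus has a segment with the same ends. By \eqref{guard}, (W) and Lemma~\ref{hide}, this pair of segments contributes an element of $\B_0$ at level $k+1$.

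Call all remaining segments \emph{bad}. Each contains at least two near faults. Expand into products every label that joins two bad segments. Each bad segment then contributes an operator on one site of level $k+1$, which may be placed at any moment of the segment.

A fault is near at most six blocks, and these are consecutive. So there are at most $3n$ bad segments. Mark each fault independently with probability $5/6$. Place each bad segment at one of its marked near faults, if it has one. The operators placed at the same fault form a single fault of level $k+1$. Count each unplaced segment as one more fault. The expected total is at most $5n/6+3n/36=11n/12$, so some marking achieves this bound.
\end{proof}

\subsection{The zero-energy states}

Our spin chain is the chain of level $k_0$. Write $\M=\M_{k_0}$ and $d=2^{q_{k_0}}$, and let $\tau$ be the translation. Let $h$ be the sum of the terms on one bond, and $h_x=\tau^x(h)$. Put $L_{k_0}=1$ and $L_{k+1}=2^kL_k$. The positions of the blocks at all levels are described by a point $\xi$ of the compact group $\Xi=\varprojlim\Z/L_k\Z$, which we equip with Haar measure. Translation acts ergodically on $\Xi$.

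For $\ell\ge3$ and a sufficiently large constant $C$, put
\[
\ell^+=\ell\exp\big(C\sqrt{\log\ell}\big),\qquad\Gamma(\ell)=\exp\big(C(\log\ell)^C\big).
\]

\begin{prop}
There are pure states $\omega_\xi$ on $\M$, $\xi\in\Xi$, with $\omega_\xi(h_x)=0$ and $\omega_\xi\circ\tau=\omega_{\xi-1}$. Put $\omega=\int\omega_\xi\,d\xi$, and call an operator $u$ \emph{centred} if $\omega_\xi(u)=0$ for all $\xi$. Every interval $X$ of at most $\ell$ sites lies in an interval $B$ of at most $\ell^+$ sites such that the following hold for self-adjoint $a\in\M_X$. Here $G$ is the projection onto $\ker H_B$.
\begin{enumerate}
\item[\textup{(a)}] $\omega_\xi(a)$ depends only on $\xi$ modulo $p$, where $p\le\ell^+$ is one of the $L_k$.
\item[\textup{(b)}] $\|GaG\|\le\max_\xi|\omega_\xi(a)|$.
\item[\textup{(c)}] If $\omega(a^2)=0$, then $\pm a\le\Gamma(\ell)\|a\|H_B$.
\end{enumerate}
Furthermore:
\begin{enumerate}
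\item[\textup{(d)}] If $u\in\B_n$ is centred and $n\ge3$, then $\omega(u^*u)\le\Gamma(n)\sum_x\omega(u^*h_xu)$.
\item[\textup{(e)}] $\omega$ is the only translation-invariant state vanishing on $h$, and its entropy density is at least $\lim_k(q_k/L_k)\log2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Phi_\xi^k$ and $\EE_\xi^k\colon\M\to\M_k$ be the compositions of the maps $\varphi$ and $\EE$ of the levels below $k$. They depend only on $\xi$ modulo $L_k$. Pull back a state of $\M_{k'}$ to all lower levels, and let $k'\to\infty$ along a subsequence. By Lemma~\ref{local}(a) we obtain consistent states on all levels that vanish on all terms. Let $\omega_\xi$ be the state on the lowest level.

Given $X$ and $k$, let $B$ be $X$ enlarged by $50L_k$ sites on each side. Apply Lemma~\ref{local}(c) successively on the levels below $k$, starting from $B$. We obtain mutually orthogonal projections $F_\xi$, indexed by $\xi$ modulo $L_k$, which are products of images of the $Z_o$. With $F=\sum F_\xi$,
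\begin{equation}\label{all}
1-F+\sum_\xi F_\xi\,\Phi^k_\xi(H_{I_\xi})\le\Gamma_kH_B ,
\end{equation}
where $I_\xi$ is the remaining interval of level $k$. At each step the interval loses at most four blocks on each side, while the support of an operator from $\M_X$ gains at most two. The support thus stays well inside the interval. Different $Z_o$ prescribe different coordinates outside this support, so
\begin{equation}\label{comp}
F_{\xi'}aF_\xi=\delta_{\xi\xi'}\,F_\xi\,\Phi_\xi^k\big(\EE^k_\xi(a)\big),\qquad a\in\M_X .
\end{equation}
Note that $\omega_\xi(F_\xi)=1$, and that $\Gamma_k$ does not depend on $X$.

Take the least $k>k_0$ with $L_{k-1}\ge\ell$. Then $k=O(\sqrt{\log\ell})$, so $|B|\le\ell^+$ and $\Gamma_k\le\Gamma(\ell)$. A support of $x$ sites at level $i$ gives one of at most $2^{-i}x+4$ sites at level $i+1$. Hence $\EE^{k-1}_\xi(a)$ acts on at most six sites, and Lemma~\ref{local}(b) applies to it. The resulting number $\lambda$ must equal $\omega_\xi(a)$. This proves (a) with $p=L_k$, as well as the covariance of $\omega_\xi$. Together with \eqref{all} and \eqref{comp} it gives
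\begin{equation}\label{ltqo}
\pm\Big(FaF-\sum_\xi\omega_\xi(a)F_\xi\Big)\le\Gamma_k\|a\|H_B .
\end{equation}

By \eqref{all} we have $G\le F$, so \eqref{ltqo} gives (b). A state dominated by a multiple of $\omega_\xi$ vanishes on $H_B$ and on $1-F_\xi$. By \eqref{ltqo} it equals $\omega_\xi$, so $\omega_\xi$ is pure. For (c), let $\|a\|=1$. Then
\[
\pm a\le\pm FaF+Fa^2F+2(1-F).
\]
All $\omega_\xi$ vanish on $a$ and $a^2$, so \eqref{all} and \eqref{ltqo} bound the right side by $\Gamma_kH_B$.

For (d), let $X$ contain the support of $u$, and choose $k=O(\log n)$ with $(11/12)^{k-k_0}n<1$. By Lemma~\ref{reduce}, $\EE^k_\xi(u)$ is a scalar plus a combination of products of terms. The images of these terms annihilate the GNS vector $\Omega_\xi$ of $\omega_\xi$, and the scalar is $\omega_\xi(u)=0$. So $Fu\Omega_\xi=0$ by \eqref{comp}. Now \eqref{all} gives $\omega_\xi(u^*u)\le\Gamma_k\,\omega_\xi(u^*H_Bu)$, and we integrate over $\xi$.

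For (e), let $\nu$ be translation invariant with $\nu(h)=0$. By (a), the operator $y=p^{-1}\sum_{x=1}^p\tau^x(a)-\omega(a)$ is centred. Applying (b) to it gives $\nu(y)=\nu(GyG)=0$, so $\nu=\omega$.

Finally, pull back the tracial state of $\M_k$ by $\EE_\xi^k$ and average over $\xi$ modulo $L_k$. The resulting state $\nu_k$ is translation invariant. Its entropy density is $(q_k/L_k)\log2$, because $\Phi^k_\xi$ and its inverse have bounded spread and the auxiliary state is pure. By Lemma~\ref{local}(a), $\nu_k(h)\to0$, so $\nu_k\to\omega$. Upper semicontinuity of the entropy density gives the bound.
\end{proof}

\section{POSITIVE ENTROPY DENSITY SURVIVES ALL WEAK LOCAL PERTURBATIONS}

For $\mu>0$ consider perturbations $v=\sum_{r\ge1}v_{[r]}$, with $v_{[r]}$ self-adjoint and supported in $[1,r]$. Put $\|v\|_\mu=\sum_re^{\mu r}\|v_{[r]}\|$.

We use the following standard facts about the Hamiltonian $\sum_x\tau^x(h+v)$; see Secs.~5.3 and 6.2 of Ref.~\citeonline{BR}. Its ground states form a weak$^*$ closed face of the state space. Its translation-invariant ground states are exactly the minimizers of $\nu(h+v)$ among translation-invariant states $\nu$. Its translation-invariant equilibrium states at temperature $\vartheta$ minimize $\nu(h+v)-\vartheta s(\nu)$.

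We also use the small incremental entangling theorem.\cite{MAVV} Let an interaction $a$ couple two systems, the smaller of dimension $D$. Then it changes their entanglement entropy in a pure state at a rate of at most $c\|a\|\log D$. The constant $c$ is universal, and arbitrary ancillas are allowed on both sides.

\begin{theor}
For every $\delta>0$ there are a dimension $d$, a nearest-neighbour interaction $h\in M_d\otimes M_d$, and a number $s\ge(1-\delta)\log d$ with the following property. For each $\mu>0$ there is $\varepsilon>0$ such that, whenever $\|v\|_\mu<\varepsilon$, the Hamiltonian $\sum_x\tau^x(h+v)$ satisfies:
\begin{enumerate}
\item[\textup{(i)}] It has exactly one translation-invariant ground state $\omega_v$, and the entropy density of $\omega_v$ is $s$.
\item[\textup{(ii)}] $\omega_v=\int\omega_{v,\xi}\,d\xi$, where all $\omega_{v,\xi}$ are pure ground states and $S_N(\omega_{v,\xi})/N\to s$ for almost every $\xi$.
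\item[\textup{(iii)}] The equilibrium entropy density is at least $s$ at every temperature, and tends to $s$ as the temperature tends to zero.
\end{enumerate}
In particular, \textup{(i)--(iii)} hold on a nonempty open set of nearest-neighbour interactions.
\end{theor}

\begin{proof}
Take the chain of Sec.~III and $s=s(\omega)$. By \eqref{rate} and part (e) of the Proposition, $s\ge(1-\delta)\log d$ if $k_0$ is large. We shall remove $v$ by a sequence of automorphisms. References (a)--(e) are to the Proposition, and $\Omega$ is the GNS vector of $\omega$.

\medskip\noindent\emph{Step 1: norms.}
An operator has \emph{type} $(n,\ell)$ if it lies in $\B_n$ and is supported in an interval of $\ell$ sites. Let $\|a\|_{n,\ell}$ be the infimum of $\sum_\alpha e^{i_\alpha}\|a_\alpha\|$ over all decompositions $a=\sum_\alpha a_\alpha$, with $a_\alpha$ of type $(i_\alpha n,i_\alpha\ell)$ and integers $i_\alpha\ge1$. This norm decreases as $n$ and $\ell$ grow.

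Let $g=-g^*$ have type $(n,\ell)$, and suppose that $\gamma=30\ell\|g\|\le1/2$. Put $\mathcal D(a)=\sum_x[\tau^x(g),a]$. Then $e^{\mathcal D}$ is an automorphism commuting with $\tau$. If $a$ has type $(in,i\ell)$, then $\mathcal D^r(a)$ has type $((i+r)n,(i+2r)\ell)$, and
\[
\frac{\|\mathcal D^r(a)\|}{r!}\le\frac{(2\ell\|g\|)^r(i+2r)^r}{r!}\|a\|\le(4\ell\|g\|)^re^{i/2+r}\|a\| .
\]
Hence $\|\mathcal D^r(a)\|_{2n,2\ell}\le2\gamma^rr!\,\|a\|_{n,\ell}$ for every $a$. Summing over $r$,
\begin{equation}\label{conj}
\begin{split}
\|e^{\pm\mathcal D}(a)-a\|_{2n,2\ell}&\le4\gamma\|a\|_{n,\ell},\\
\|e^{\mathcal D}(a)-a-\mathcal D(a)\|_{2n,2\ell}&\le4\gamma^2\|a\|_{n,\ell}.
\end{split}
\end{equation}

\medskip\noindent\emph{Step 2: the induction hypothesis.}
Put
\[
n_j=2^{j^2},\qquad\ell_j=2^{j^b},\qquad\eta_j=\exp\big(-(3/2)^j\big),
\]
with an integer $b$ to be chosen below. For $j\ge j_0$ we construct automorphisms $\beta_j$ commuting with $\tau$, numbers $e_j$, and self-adjoint $f_j,v_j$ such that
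\begin{equation}\label{ind}
\nu\big(\beta_j(h+v)\big)=e_j+\nu(h+f_j+v_j)
\end{equation}
for every translation-invariant state $\nu$. We require that:
\begin{itemize}
\item $\|v_j\|_{n_j,\ell_j}<\eta_j$;
\item $f_j$ has type $(n_j,\ell_j)$, and $\omega(f_j^2)=0$;
\item $\pm f_j\le\sum_x\theta_xh_x$ with $\theta_x\ge0$, and both $\|f_j\|$ and $\sum_x\theta_x$ are at most $\sum_{j_0\le i<j}\eta_i^{1/2}$.
\end{itemize}
We take $j_0$ so large that the last sum is always below $1/4$, and that $n_{j_0},\ell_{j_0}\ge1/\mu$. An operator on $r$ sites lies in $\B_r$, so $\|v\|_{n_{j_0},\ell_{j_0}}\le e\|v\|_\mu$. With $\varepsilon=\eta_{j_0}/e$, the induction starts from the identity automorphism, $e_{j_0}=0$, $f_{j_0}=0$ and $v_{j_0}=v$.

Now fix $j$, write $n,\ell,\eta,f$ for $n_j,\ell_j,\eta_j,f_j$, and put $m=2^j$. The symbol $K_j$ denotes numbers bounded by $\exp(Cj^C)$, with $C$ independent of $j_0$ and $v$. All intervals below contain the site $1$.

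Decompose $v_j$ into self-adjoint pieces as in the definition of its norm. The pieces with $i_\alpha>m$ have a sum $v''$ with $\|v''\|_{2n,2\ell}\le e^{-m/2}\eta$. Translate the other pieces into $[1,m\ell]$, and call their sum $v'$. With $p$ from (a), the operator
\[
y=\frac1p\sum_{x=1}^p\tau^x(v')-\omega(v')
\]
is centred. It has type $(mn,\ell_*)$ with $\ell_*=2(m\ell)^+$, and $\|y\|\le2\eta$. Moreover $\nu(v_j)=\omega(v')+\nu(y+v'')$ for translation-invariant $\nu$.

\medskip\noindent\emph{Step 3: the linear equation.}
On vectors $u\Omega$ with $u$ local, let $H=\sum_xh_x$ and $W=\sum_x\tau^x(f)$. All summands annihilate $\Omega$, so $H$ and $W$ act on $u$ by commutators, and they preserve centredness. Applying $H$ enlarges the support of $u$ by one site on each side and \emph{adds no faults}. Applying $W$ enlarges it by at most $\ell$ sites on each side and adds at most $n$ faults. We solve $(H+W)u\Omega=y\Omega$ approximately, using $H$ many times but $W$ only $m$ times.

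Put $\Delta=\Gamma(2mn)$ and $\rho=C_1(\ell_*+m\ell+m^2\Delta)$, with a large absolute constant $C_1$. Let $\mathcal K$ be the finite-dimensional space of vectors $u\Omega$ with $u\in\B_{2mn}$ centred and supported in $[-\rho,\rho]$. Let $\hat H,\hat W$ be the compressions of $H,W$ to $\mathcal K$. By (d) and the induction hypothesis,
\[
\Delta^{-1}\le\hat H\le M:=52\rho,\qquad\pm\hat W\le\hat H/4 .
\]
Chebyshev approximation gives a real polynomial $\zeta$ of degree at most $J=\lceil2\sqrt{M\Delta}\,\rceil$ with $|1-x\zeta(x)|\le1/4$ on $[\Delta^{-1},M]$. Put $A=1-(\hat H+\hat W)\zeta(\hat H)$. Then
\[
\|\hat H^{-1/2}A\hat H^{1/2}\|\le\tfrac14+\tfrac14\cdot\tfrac54=\tfrac9{16}.
\]
Define $u\Omega=\zeta(\hat H)\sum_{i<m}A^iy\Omega\in\mathcal K$, so that $y\Omega-(\hat H+\hat W)u\Omega=A^my\Omega$.

For $C_1$ large we have $\ell_*+m(J+1+\ell)\le\rho$, and at most $mn$ faults are added to those of $y$. So $\hat H$ and $\hat W$ agree with $H$ and $W$ on every vector that occurs here. It follows that
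\begin{equation}\label{lin}
\|u\Omega\|\le K_j\eta,\qquad\|y\Omega-(H+W)u\Omega\|\le K_j(9/16)^m .
\end{equation}

\medskip\noindent\emph{Step 4: the next automorphism.}
Let $G\in\B_0$ be the projection given by the Proposition for the support of $u$. By (a) and (b), every $a$ with that support satisfies
\begin{equation}\label{vec}
\|aG\|^2\le\max_\xi\omega_\xi(a^*a)\le p\,\|a\Omega\|^2 .
\end{equation}
Also $GuG=0$, by (b) applied to the real and imaginary parts of $u$. So $g=uG-Gu^*$ is anti-self-adjoint, lies in $\B_{2mn}$, and satisfies $g\Omega=u\Omega$ and $\|g\|\le K_j\eta$. Put
\[
r=y+\sum_x[g,\tau^x(h+f)] .
\]
This operator is self-adjoint, lies in $\B_{3mn}$, and has norm at most $K_j\eta$. The vector $r\Omega$ is the residual in \eqref{lin}.

Let $G'$ be the projection for the support of $r$, and put $f'=(1-G')r(1-G')$. Then $f'\Omega=0$, and \eqref{vec} for $r$ gives
\[
\|r-f'\|\le2\|rG'\|\le K_j(9/16)^m .
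\]
By (c), $\pm f'\le\sum_x\theta'_xh_x$ with $\theta'_x\ge0$ and $\sum_x\theta_x'\le K_j\eta$.

We check the types. We have $3mn\le n_{j+1}/2$. The supports arise from $\ell$ by a bounded number of the following operations: passing from $x$ to $x^+$, multiplying by $m$ or by a constant, and adding $m^2\Delta$. Here $\log\Delta=O(j^{c})$ with $c$ independent of $b$. So the binary logarithms of their lengths are at most $j^b+O(j^{b/2})+O(j^c)$. Fix $b>\max(2,c+1)$. For large $j$ this is below $(j+1)^b-1$, so $g$, $r$ and $f'$ have type $(n_{j+1}/2,\ell_{j+1}/2)$.

Let $\alpha_j=e^{\mathcal D}$ be generated by $g$. For translation-invariant $\nu$ we have $\nu(y+\mathcal D(h+f))=\nu(r)$. Applying \eqref{ind} to $\nu\circ\alpha_j$ therefore gives \eqref{ind} at stage $j+1$, with
\begin{gather*}
\beta_{j+1}=\alpha_j\circ\beta_j,\qquad e_{j+1}=e_j+\omega(v'),\qquad f_{j+1}=f+f',\\
v_{j+1}=(r-f')+v''+(\alpha_j-1-\mathcal D)(h+f)+(\alpha_j-1)(v_j).
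\end{gather*}
By \eqref{conj},
\[
\|v_{j+1}\|_{n_{j+1},\ell_{j+1}}\le K_j\big((9/16)^m+e^{-m/2}+\eta^2\big).
\]
If $j_0$ is large, this is less than $\eta^{3/2}=\eta_{j+1}$, and also $K_j\eta\le\eta^{1/2}$. The induction is complete.

\medskip\noindent\emph{Step 5: the limit.}
The numbers $\gamma$ in \eqref{conj} are at most $K_j\eta_j$, which is summable. For local $a$, the norms $\|\beta_j(a)\|_{n_j,\ell_j}$ therefore stay bounded, and $\beta_j(a)$ converges. So does $\beta_j^{-1}(a)$, since
\[
\|\beta_{j+1}^{-1}(a)-\beta_j^{-1}(a)\|=\|\alpha_j^{-1}(a)-a\| .
\]
The limit $\beta$ is thus an automorphism commuting with $\tau$. With $e_\infty=\lim e_j$, equation \eqref{ind} gives
\[
\tfrac34\nu(h)\le\nu\big(\beta(h+v)\big)-e_\infty\le\tfrac54\nu(h)
\]
for all translation-invariant $\nu$. By (e), the only translation-invariant ground state is $\omega_v=\omega\circ\beta$.

The states $\omega_{v,\xi}=\omega_\xi\circ\beta$ are pure, and they depend continuously on $\xi$ by (a). Their average over any cylinder set of $\Xi$ is dominated by a multiple of $\omega_v$, so it is a ground state. Shrinking the cylinder shows that each $\omega_{v,\xi}$ is a ground state.

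At most $2\ell_{j+1}$ translates of the generator of $\alpha_j$ cross the ends of an interval. Apply the small incremental entangling theorem to purifications in finite volume, and pass to the limit. For every state $\nu$ and every $N$ this gives
\[
|S_N(\nu\circ\alpha_j)-S_N(\nu)|\le2c\,\ell_{j+1}^2K_j\eta_j\log d .
\]
The right side is summable in $j$, so $\beta$ changes $S_N$ by a bounded amount. This proves (i).

By (a), the restriction of $\omega$ to $N$ sites is a mixture of at most $N^+$ restrictions of the $\omega_\xi$. Hence $\int S_N(\omega_\xi)\,d\xi=S_N(\omega)+O(\log N)$. Subadditivity of entropy and Kingman's ergodic theorem give $S_N(\omega_\xi)/N\to s$ for almost every $\xi$. This proves (ii).

Finally, let $\nu_\vartheta$ be a translation-invariant equilibrium state at temperature $\vartheta$. Comparison with $\omega_v$ gives
\[
0\le\nu_\vartheta(h+v)-e_\infty\le\vartheta\,\big(s(\nu_\vartheta)-s\big).
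\]
So $s(\nu_\vartheta)\ge s$, and $\nu_\vartheta\to\omega_v$ as $\vartheta\to0$. Upper semicontinuity of the entropy density gives (iii).
\end{proof}

\subsection*{Conclusion and Outlook}

Linear entropy growth occurs in the ground states of an open set of nearest-neighbour chains, and the third law of thermodynamics fails throughout this set. Gapped pure ground states of finite-range chains have bounded entropy.\cite{Hastings} For finite-range perturbations, almost every $\omega_{v,\xi}$ is therefore gapless, and the theorem also provides a stable gapless phase without any protecting symmetry.

Our pure ground states remember the position $\xi$ of the hierarchy of blocks. We do not know whether an open set of interactions can have pure \emph{translation-invariant} ground states with superlogarithmic entropy. We also have no useful estimates for $d$ and $\varepsilon$, and it would be interesting to decide whether the third law holds generically for nearest-neighbour chains of small spins. Finally, Sec.~IV uses only the properties listed in the Proposition. Any simpler frustration-free chain with these properties would be stable for the same reason.

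\end{document}
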